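\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{quest}[equation]{Question}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\SSu}{SS}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
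\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\Sigma}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sG}{\mathsf G}
\newcommand{\sC}{\mathsf C}
\newcommand{\vi}{\textup{\textsf{(i)}}\ }
\newcommand{\vii}{\textup{\textsf{(ii)}}\ }
\newcommand{\viii}{\textup{\textsf{(iii)}}\ }
\newcommand{\viv}{\textup{\textsf{(iv)}}\ }

\begin{document}
\title{Equidistribution of automorphic periods via convolution on $\Bun_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bun_n$ be the stack of rank $n$ bundles on a smooth projective curve. Mirror symmetry predicts that a Lagrangian subvariety of $T^*\Bun_n$, such as one of Gaiotto's, is dual to a unitary bundle on the space of local systems, of rank equal to the degree of the Lagrangian over the Hitchin base. We prove a counterpart of this prediction over finite fields. For any pure perverse sheaf on $\Bun_n$ and almost every unramified cusp form, the corresponding period is the trace of a unitary matrix. As the field grows, these matrices become equidistributed in cosets of a compact group. In large characteristic, their size is the degree of the characteristic cycle over the Hitchin base. This extends the equidistribution theorems of Deligne, Katz and Forey--Fres\'an--Kowalski from characters to cusp forms on $GL_n$.
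\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Statement of the result}

Throughout, $k=\mathbb F_q$ has characteristic $p$, $k_m$ is its extension of degree $m$, and $Q=q^m$. We fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\C$, to which weights and half Tate twists refer. A `complex' over $k_m$ is a mixed Weil complex with integral weights, and $t_\F$ is the trace function of $\F$. Cohomology is taken over $\bar k$. Implied constants never depend on $m$, or on the local system $\sigma$ below.

Fix a smooth projective geometrically connected curve $\X/k$ of genus $g\geq2$, with canonical bundle $K$. Let $\B$ be the stack $\Bun_n(\X)$ rigidified along the scalars. It is smooth of dimension $d=n^2(g-1)+1$ and has the same perverse sheaves as $\Bun_n$. We write $\Aut E$ for the group of automorphisms of $E$ modulo scalars. Put
\[E_0=K^{n-1}\oplus\dots\oplus K\oplus\mathcal O,\]
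and let $\B^N$ be the component where $\deg E=\deg E_0+N$. Complexes on $\B$, other than Hecke eigensheaves, are supported on finitely many components. For a locally closed substack $S$, let $\IC(S)$ be the intersection complex of $\overline S$, of weight $0$. We put $\W=\IC(\{E_0\})$.

Let $\Pi_m$ be the set of rank $n$ Weil local systems on $\X_{k_m}$ that are geometrically irreducible and pure of weight $0$. Under unramified twists, $\Pi_m$ is a finite union of circles. We give it the invariant probability measure for which all circles have the same mass. Frenkel, Gaitsgory and Vilonen \cite{FGV} attach to $\sigma\in\Pi_m$ a Hecke eigensheaf $\A_\sigma$, whose trace function $f_\sigma$ is the cusp form with parameter $\sigma$. For a complex $\F$ on $\B$, we put $H_\sigma(\F)=H_c^\bullet(\B,\F\otimes\A_\sigma)$ and define the \emph{period}
\begin{equation}\label{period}
\widehat\F(\sigma)=\sum_{E\in\B(k_m)}\frac{t_\F(E)f_\sigma(E)}{|\Aut E|}=\sum_i(-1)^i\tr\bigl(\Fr^m,H^i_\sigma(\F)\bigr).
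\end{equation}
The second equality is the trace formula \cite{Su1}. The space $H_\sigma(\W)$ is a line, see Lemma \ref{l:unit}. We shift and twist $\A_\sigma$ so that this line is in degree $0$ and Frobenius acts on it trivially. With this normalization, the mean square of $f_\sigma$ on each component tends to $1$.

Finally, let $h:T^*\B\to A=\bigoplus_{i=1}^nH^0(\X,K^i)$ be the Hitchin map. The characteristic cycle $\CC(\F)$ has dimension $d=\dim A$. We let $\deg_h\F$ denote its degree over the generic point of $A$.

\begin{thm}\label{main}
Let $\F$ be a perverse sheaf on $\B$, defined over $k$ and pure of weight $0$.

\vi For every $\sigma$, the space $H_\sigma(\F)$ is finite dimensional, $H^i_\sigma(\F)$ is pure of weight $i$, and $\dim H^i_\sigma(\F)=\dim H^{-i}_\sigma(\F)$. The Euler characteristic $r=r(\F)$ of $H_\sigma(\F)$ is independent of $\sigma$.

\vii There is a subset $\Pi_m^\circ\subset\Pi_m$, of measure $1-O(Q^{-1})$, on which $H^i_\sigma(\F)=0$ for all $i\neq0$. Thus, on $\Pi_m^\circ$ one has $\widehat\F(\sigma)=\tr\theta_\sigma$, where $\theta_\sigma$ is the conjugacy class in $U(r)$ with the same eigenvalues as $\Fr^m$.

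\viii There are a closed subgroup $\sC\subset U(r)$ and an element $\xi\in U(r)$ normalizing it, such that for any continuous class function $\varphi$ on $U(r)$,
\[\int_{\Pi_m^\circ}\varphi(\theta_\sigma)\,d\sigma-\int_{\sC}\varphi(\xi^mc)\,dc\ \longrightarrow\ 0\qquad(m\to\infty).\]
If $\F$ is geometrically simple and $r>0$, then $\sC$ acts irreducibly on $\C^r$.

\viv If $p>2n^2g$, then $r=\deg_h\F$.
\end{thm}

\begin{cor}\label{c:sub}
Let $S\subset\B$ be a geometrically integral locally closed substack, of finite type over $k$ and of dimension $s$. Let $r$ and $\theta_\sigma$ be attached to $\IC(S)$. Then, outside a subset of $\Pi_m$ of measure $O(Q^{-1})$,
\[Q^{-s/2}\sum_{E\in S(k_m)}\frac{f_\sigma(E)}{|\Aut E|}=(-1)^s\tr\theta_\sigma+O(Q^{-1/2}).\]
If $p>2n^2g$, then $r$ is at least the degree over $A$ of the conormal bundle to the smooth locus of $S$.
\end{cor}

So almost every cusp form has square root cancellation on a given substack. For $p>2n^2g$, this is sharp for a positive proportion of forms whenever the conormal bundle dominates the Hitchin base.

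The theorem is motivated by a construction of Gaiotto \cite{Ga}, which Ginzburg and Rozenblyum \cite{GR} extended to all Hamiltonian $G$-manifolds $M$ with a scaling action. It produces a conic isotropic substack of $T^*\Bun_G$. Over $\C$, its Lagrangian components are closures of conormal bundles, like those in the corollary. The mirror of such a Lagrangian should be a hyperholomorphic bundle, whose rank is the number of intersection points with a general Hitchin fiber, see \cite{Ga,Hi,HH}. In the dictionary of \cite{BZSV}, a period is the trace of Frobenius on a fiber of the mirror. For hyperspherical $M$, this trace is expected to be given by an $L$-value; see \cite{CW} for recent work on the Gross--Prasad case. For general $M$, no such formula is expected. Theorem \ref{main} produces the unitary matrices, of the predicted size, for every period. The group $\sC$ plays the role of the holonomy group.

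On commutative algebraic groups, equidistribution theorems of this kind are due to Deligne \cite{De1}, Katz \cite{Ka2}, and Forey--Fres\'an--Kowalski \cite{FFK}; see \cite{BS,Zu} for recent developments. For $n=1$, our theorem concerns the Jacobian. In that case, parts (ii) and (iii) are results of \cite{FFK}, which builds on Kr\"amer--Weissauer \cite{KW}, and part (iv) is the index formula of \cite{FK,Sa}.

For $n>1$, the stack $\B$ is not a group, and the cusp forms are not the points of a variety. A multiplication of functions on $\B$, dual to the pointwise product in $\sigma$, was proposed by Kontsevich \cite{Ko}. We construct it on pure sheaves, by showing that they are generated from $\W$ by Hecke functors, up to Eisenstein series. Generic vanishing is then deduced from the rigidity of this product and Bessel's inequality.

\section{Hecke eigensheaves}

For a finite set $I$ and a representation $V$ of $GL_n^I$, the geometric Satake equivalence gives a complex on the Hecke stack over $\X^I$. We normalize it to be perverse of weight $0$ on the Grassmannian fibers. It defines a functor $T_V$, from complexes on $\B$ to complexes on $\X^I\times\B$. These functors are natural in $V$, and are compatible with composition, permutations of $I$, and restriction to diagonals, see \cite[\S2]{G2}. Our convention is that the standard representation raises the degree by one. Let $V_\sigma$ be the local system on $\X^I$ associated with $V$ and $\sigma$.

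\begin{defn}
A \emph{kernel} is a triple $\K=(I,\cP,V)$, where $\cP$ is a complex on $\X^I$. We put
\[T_\K\F=\mathrm{pr}_{\B*}(\cP\otimes T_V\F),\qquad h_\sigma(\K)=H^\bullet(\X^I,\cP\otimes V_\sigma).\]
A kernel is \emph{pure} if $\cP$ is a shift of a pure perverse sheaf. If $\cP$ and $V$ are equivariant under a group $\Gamma$ of permutations of $I$, we write $T_\K^\Gamma\F$ for the $\Gamma$-invariant summand of $T_\K\F$.
\end{defn}

Kernels have an external product, and $T_{\K\boxtimes\K'}=T_\K T_{\K'}$.

Fix a nontrivial additive character $\psi$ of $k$, extended to $k_m$ by the trace. Let $\Bun'$ classify bundles $E$ of degree $\deg E_0$ with a nonzero map $K^{n-1}\to E$. Let $\mathcal Q$ classify flags of bundles $E_1\subset\dots\subset E_n$ with isomorphisms between the $i$-th graded piece and $K^{n-i}$. There are a forgetful map $\nu:\mathcal Q\to\Bun'$ and a function $\mathrm{ev}:\mathcal Q\to\mathbb A^1$, the sum of the $n-1$ successive extension classes in $H^1(K)$. The following result is proved in \cite[\S\S3--10]{FGV}, see also \cite{G1}.

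\begin{thm}\label{t:fgv}
For each $\sigma\in\Pi_m$, there is a shifted perverse sheaf $\A_\sigma$, functorial in $\sigma$, such that:

\vi The transpose of $T_V$ takes $\A_\sigma$ to $V_\sigma\boxtimes\A_\sigma$, compatibly with Frobenius and with the structures on $T_V$ listed above.

\vii For bundles $F,M$ of positive ranks with sum $n$, the compactly supported cohomology of $\A_\sigma$ on the stack of extensions of $M$ by $F$ vanishes.

\viii The pull-back of $\A_\sigma$ to $\Bun'$ is $\nu_!\,\mathrm{ev}^*\mathcal L_\psi$, up to shift and twist.
\end{thm}

In \cite{FGV}, part (i) is stated for external powers of the standard representation, equivariantly for the symmetric groups. Restriction to diagonals and Schur--Weyl duality give it for polynomial representations. Inverting the determinant gives it in general, cf. \cite[\S3]{G2}. By the projection formula, we obtain isomorphisms
\begin{equation}\label{e:mult}
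H_\sigma(T_\K\F)\cong h_\sigma(\K)\otimes H_\sigma(\F),
\end{equation}
natural in $\cP,V,\F$, with the same compatibilities.

Call a bundle \emph{very unstable} if two consecutive Harder--Narasimhan slopes differ by more than $2g-2$. The corresponding step $F\subset E$ then satisfies
\begin{equation}\label{e:vu}
\Ext^1(E/F,F)=0,\qquad\Hom(F,E/F\otimes K)=0.
\end{equation}
Let $\U^N\subset\B^N$ be the open substack where the smallest slope is at least $N/n$, and put $\U=\bigsqcup\U^N$. Each $\U^N$ has finite type, and every bundle outside $\U$ is very unstable. The group $\Aut E_0$ has the form $\Gm^{n-1}\ltimes U$ with $U$ unipotent. We put $u=\dim U$.

\begin{lem}\label{l:unit}
\vi The stalks of $\A_\sigma$ at very unstable bundles vanish.

\vii Every point of $\overline{\{E_0\}}\smallsetminus\{E_0\}$ is very unstable.

\viii The space $H_\sigma(\W)$ is one dimensional.
\end{lem}

\begin{proof}
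Part (i) follows from \eqref{e:vu} and Theorem \ref{t:fgv}(ii).

Let $E$ be a specialization of $E_0$, with slopes $\mu_1\geq\dots\geq\mu_n$. The numbers $\mu_i-(n-i)(2g-2)$ have nonnegative partial sums and total sum zero. If $E$ is not very unstable, these numbers are nondecreasing, so they all vanish. Thus $E$ lies in the Harder--Narasimhan stratum of $E_0$, and its graded pieces are those of $E_0$ by continuity. Then $\dim\End E\leq\dim\End E_0$, which for a specialization forces $E\cong E_0$. This proves (ii).

By (i) and (ii), $H_\sigma(\W)$ is a shift of $H_c^\bullet(B\Aut E_0,\A_\sigma)$. Let $s_0:K^{n-1}\to E_0$ be the first summand. The automorphism group of $(E_0,s_0)\in\Bun'$ maps isomorphically to $\Aut E_0$. The fiber of $\nu$ at this point is $\Gm^{n-1}$, since the flag must be the Harder--Narasimhan flag. The group acts transitively on the fiber with stabilizer $U$, and $\mathrm{ev}=0$ there. By Theorem \ref{t:fgv}(iii), our space is a shift of $H_c^\bullet(BU)$.
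\end{proof}

We use two facts due to Deligne \cite{Il}. On a proper variety, tensoring with a local system multiplies the Euler characteristic by its rank. On any variety, pull-back to a Galois \'etale cover of degree prime to $p$ multiplies $\chi_c$ by the degree. In particular,
\begin{equation}\label{e:chi}
\chi\bigl(h_\sigma(\K)\bigr)=\dim V\cdot\chi(\X^I,\cP).
\end{equation}

\begin{lem}\label{l:h}
For any kernel, $\dim h_\sigma(\K)$ is bounded independently of $\sigma$. If $\K$ is $\Gamma$-equivariant and $\cP$ is perverse of weight $0$, then $h^i_\sigma(\K)^\Gamma$ is pure of weight $i$ and has the same dimension as $h^{-i}_\sigma(\K)^\Gamma$.
\end{lem}

\begin{proof}
For the bound, we may assume that $\cP$ is perverse, and we use induction on the dimension of its support. Let $\imath$ be the inclusion of a general hyperplane section. By Artin's theorem, the cohomology of $\cP\otimes V_\sigma$ in nonzero degrees is bounded by that of $\imath^*\cP\otimes V_\sigma$ and $\imath^!\cP\otimes V_\sigma$. Degree zero is then controlled by \eqref{e:chi}. The second assertion follows from Deligne's purity theorem and from hard Lefschetz \cite{BBD} for a $\Gamma$-invariant ample class.
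\end{proof}

By a \emph{simple sheaf} we mean a geometrically simple perverse sheaf, defined over some $k_m$ and pure of weight $0$. We identify those that are isomorphic over $\bar k$.

The decomposition theorem applies to projective morphisms to $\B$, although $\B$ is not quasi-compact. Indeed, relative hard Lefschetz can be checked on charts, and it splits the direct image into its perverse cohomology sheaves. A pure perverse sheaf is, over $\bar k$, a locally finite sum of simple sheaves, because it is semisimple on every open substack of finite type \cite{Su2}. In particular, this applies to $T_\K\F$ for a pure kernel $\K$ and a pure perverse sheaf $\F$.

\section{Fourier expansion}

For a complex $\cC$ on $\B$, put
\[[\cC]=\sum_{i,w}(-1)^iv^w\,\bigl[\mathrm{gr}^W_w\,{}^p\!H^i(\cC)\bigr].\]
This is a locally finite combination of simple sheaves with coefficients in $\Z[v^{\pm1}]$. It is additive in triangles. By the Chebotarev theorem, it is determined by the trace functions of $\cC$ over all finite extensions.

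For $0<j<n$, consider the stack of pairs $E'\subset E$, where $E$ is a rank $n$ bundle and $E'$ is a subsheaf of rank $j$, both of fixed degrees. It has a projective map $\sfp$ to $\B$, and a smooth map $\sfq$ to the stack of pairs $(E',E/E')$. All these stacks are rigidified along the scalars. We write $\Eis=\sfp_*\sfq^*$, for both complexes and functions.

\begin{defn}
A simple sheaf on $\B$ is \emph{Eisenstein} if, up to shift, it is a direct summand over $\bar k$ of $T_\K\Eis(\G')$, for some pure kernel $\K$ and some simple sheaf $\G'$. We write $x\equiv y$ if the classes $x,y$ have the same coefficient at every simple sheaf that is not Eisenstein.
\end{defn}

This notion plays the same role as the degenerate sheaves of \cite{G1}.

\begin{lem}\label{l:eis}
\vi If $\G$ is Eisenstein, then $H_\sigma(\G)=0$ for all $\sigma$.

\vii One has $[\cC]\equiv0$ if $\cC=\Eis(\cC')$, or if all nonzero stalks of $\cC$ are at very unstable bundles.

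\viii The functors $T_\K^\Gamma$ respect the relation $\equiv$.
\end{lem}

\begin{proof}
For (i), by \eqref{e:mult} it suffices to show that $\sfq_!\sfp^*\A_\sigma=0$. On the fiber of $\sfq$ over $(E',M)$, consider the map that remembers the saturation $F$ of $E'$, an extension of $M_{\mathrm{tors}}$ by $E'$. Its fibers are affine bundles over the stacks of extensions of $M/M_{\mathrm{tors}}$ by $F$. So Theorem \ref{t:fgv}(ii) applies.

The first case of (ii), and part (iii), follow by expanding all complexes into simple sheaves. Over an open substack of finite type, only finitely many terms contribute. For the second case of (ii), we may assume that $\cC$ is extended by zero from one Harder--Narasimhan stratum. By \eqref{e:vu}, its trace function depends only on $(F,E/F)$. Since $F$ is the only subbundle with the given Harder--Narasimhan data, this function has the form $\Eis(t_{\cC'})$.
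\end{proof}

A \emph{chain} of length $j$ in $E$ consists of a flag of subbundles $E_1\subset\dots\subset E_j\subset E$, whose graded pieces $L_1,\dots,L_j$ are line bundles, and nonzero maps
\[\phi_0:K^{n-1}\to L_1,\qquad\phi_i:L_i\to L_{i+1}\otimes K\quad(1\leq i<j),\]
where $\phi_0$ is taken up to a scalar. Let $\epsilon_i\in\Ext^1(L_{i+1},L_i)$ be the extension classes. For a chain $c$, put $\psi(c)=\psi\bigl(\sum_{i\geq1}\langle\epsilon_i,\phi_i\rangle\bigr)$, using Serre duality.

For a chain of length $n$, the data $(L_\bullet,\phi_\bullet)$ amount to the tuple of divisors $D=(D_0,\dots,D_{n-1})$, where $D_i=\mathrm{div}\,\phi_i$. On $\B^N$, one has $\sum(n-i)\deg D_i=N$. For a closed point $x$, let $\lambda_x$ be the partition whose parts are the multiplicities at $x$ of $D_0+\dots+D_{i-1}$, for $1\leq i\leq n$. Put $\lambda(D)=\sum\deg x\cdot\lambda_x$. The groupoid of iterated extensions of the $L_i$ has mass
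\[\mathrm{vol}_D=\prod_{i<j}Q^{-\chi(L_i\otimes L_j^{-1})}=Q^{\,n-1-u+2\langle\rho,\lambda(D)\rangle},\]
where $\rho$ is the half-sum of the positive roots.

Define the Poincar\'e series $P_D(E)=\sum\psi(c)$, a sum over the chains of length $n$ in $E$ with divisors $D$. The Casselman--Shalika formula, in the form of \cite[\S5]{FGKV}, says that
\begin{equation}\label{e:cs}
P_D=Q^{\langle\rho,\lambda(D)\rangle}\Bigl(\prod_x\tau_{\lambda_x,x}\Bigr)P_0.
\end{equation}
Here $\tau_{\lambda,x}$ is the Hecke operator at $x$ whose Satake transform is the character of $V_\lambda$.

Summing over $\phi_1,\dots,\phi_{n-1}$, we see that $P_0(E)$ is the sum of $\prod_i(Q\cdot1_{\epsilon_i=0}-1)$ over the flags with $L_i\cong K^{n-i}$. Expand this product. A term that does not involve $\epsilon_j$ is in the image of $\Eis$, for the subbundle $E_j$. The remaining term is $Q^{n-1}$ times the characteristic function of $E_0$. By Lemmas \ref{l:unit}(ii) and \ref{l:eis}(ii), we get
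\begin{equation}\label{e:P0}
P_0=\pm Q^{(n-1-u)/2}\,t_\W+t_\cC,\qquad\text{where }[\cC]\equiv0\text{ and }\widehat\cC=0.
\end{equation}

For functions on $\B(k_m)$, put $\langle\varphi,\varphi'\rangle=\sum\varphi(E)\varphi'(E)/|\Aut E|$ and $\|\varphi\|^2=\langle\varphi,\bar\varphi\rangle$. The next lemma is the expansion of Piatetski-Shapiro and Shalika, with the degenerate terms retained.

\begin{lem}\label{l:fourier}
Let $N>2n^2(g-1)$ and $e=N-n^2(g-1)$. For any function $\varphi$ supported on $\U^N(k_m)$, one has a finite expansion
\[\frac{Q^e-1}{Q-1}\,\varphi=\sum_D\kappa(D)P_D+\sum_\beta\Eis(\kappa_\beta),\qquad\kappa(D)=\frac{\langle\varphi,\overline{P_D}\rangle}{\mathrm{vol}_D}.\]
If $\varphi$ is the trace function of a complex independent of $m$, then so are $\kappa$ and the $\kappa_\beta$.
\end{lem}

\begin{proof}
On $\U^N$, one has $\Hom(E,K^n)=0$, so $\dim\Hom(K^{n-1},E)=e$. The left side is therefore the sum of $\varphi(E)$ over all chains of length $1$.

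Suppose, more generally, that we are given a sum $\sum_c\psi(c)\varphi_j$ over chains of length $j<n$. Assume that $\varphi_j$ depends only on $(L_\bullet,\phi_\bullet)$, on $M=E/E_j$, and on the class $\epsilon\in\Ext^1(M,L_j)$. Expand $\varphi_j$ in the characters $\psi(\langle\epsilon,s\rangle)$, where $s\in\Hom(L_j,M\otimes K)$. The term $s=0$ is a sum, over $E_j$, of a function of $(E_j,M)$. So it is a sum of terms $\Eis(\kappa_\beta)$. A nonzero $s$ is the same as a line subbundle $L_{j+1}\subset M$ with a nonzero map $\phi_j$, and then $\langle\epsilon,s\rangle=\langle\epsilon_j,\phi_j\rangle$. Hence the other terms form a sum of the same kind over chains of length $j+1$, where $\varphi_{j+1}$ is the Fourier coefficient of $\varphi_j$.

After $n-1$ steps, $\varphi_n$ is the average of $\varphi\bar\psi$ over all iterated extensions, which is $\kappa(D)$. Each step is a pull-back, a tensor product with $\mathcal L_\psi^{-1}$, a direct image along a stack of extensions, and a Tate twist. All of them take place on stacks of finite type. This gives the last assertion.
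\end{proof}

\begin{prop}\label{p:gen}
Let $N,e$ be as above, and let $\F$ be a complex on $\B^N$. There are finitely many equivariant kernels $\K_\alpha=(I_\alpha,\cP_\alpha,V_\alpha)$, with $|I_\alpha|\leq N$ and with $\cP_\alpha$ zero on all diagonals, such that
\[(1+v^2+\dots+v^{2e-2})\,[\F]\ \equiv\ \sum_\alpha\bigl[T^{\Gamma_\alpha}_{\K_\alpha}\W\bigr].\]
\end{prop}

\begin{proof}
By Lemma \ref{l:eis}(ii), we may assume that $\F$ is extended by zero from $\U^N$. Apply Lemma \ref{l:fourier} to $t_\F$. Stratify the space of tuples $D$ by the multiset $\{\lambda_i\}_{i\in I}$ of nonzero partitions at geometric points. Clearly $|I|\leq N$. The points of a stratum are those of $\X^I_\circ/\Gamma$, where $\X^I_\circ$ is the complement of the diagonals and $\Gamma$ permutes equal partitions.

Put $V=\boxtimes_iV_{\lambda_i}$. The functor $T_V$ descends to $\X^I_\circ/\Gamma$, and at a rational point $D$ it induces the operator $\pm\prod_x\tau_{\lambda_x,x}$. The sign is a constant times the value of a sign character of $\Gamma$ on Frobenius. By \eqref{e:cs}, the sum of $\kappa(D)P_D$ over the stratum is thus obtained by applying $T^\Gamma_\K$ to $P_0$. Here $\cP$ is the extension by zero of the pull-back of the complex with trace function $\kappa$, up to a shift, a twist and a sign character. Now use \eqref{e:P0} and Lemma \ref{l:eis}, and absorb the constant of \eqref{e:P0} into $\cP$.
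\end{proof}

\begin{cor}\label{c:pure}
Let $\G$ be a simple sheaf.

\vi Either $\G$ is Eisenstein, or it is a direct summand over $\bar k$ of $T_\K\W$ for some pure kernel $\K$.

\vii The dimension of $H_\sigma(\G)$ is bounded independently of $\sigma$, and $H^i_\sigma(\G)$ is pure of weight $i$.

\viii One has $\dim H^i_\sigma(\G)=\dim H^{-i}_\sigma(\G)$.
\end{cor}

\begin{proof}
We may assume that $\G$ is not Eisenstein. Tensoring bundles with $\mathcal O(\pm x)$ is an invertible functor of the form $T_\K$, with $h_\sigma(\K)$ a line of weight $0$. So we may also assume that Proposition \ref{p:gen} applies. Replace each $\cP_\alpha$ by the pieces $\mathrm{gr}^W_w\,{}^p\!H^i(\cP_\alpha)$. We obtain
\begin{equation}\label{e:gen}
c\,[\G]\equiv\sum_\gamma c_\gamma[\cC_\gamma],\qquad c,c_\gamma\in\Z[v^{\pm1}],\quad c\neq0,
\end{equation}
where each $\cC_\gamma$ has the form $T^\Gamma_\K\W$, with $\cP$ perverse of weight $0$. Hence $\G$ is a constituent of some $\cC_\gamma$. The decomposition theorem gives (i).

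The perverse filtration of $\cC_\gamma$ is Frobenius stable. Over a finite extension of $k$, it can be refined to a filtration with geometrically simple quotients, and this filtration splits over $\bar k$. Thus, after a shift and the matching twist, $H_\sigma(\G)$ is a Frobenius subquotient of $h_\sigma(\K)$. Lemma \ref{l:h} gives (ii).

Define a $\Z[v^{\pm1}]$-linear map $b_\sigma$ on classes by $b_\sigma[\G']=\sum(-v)^i\dim H^i_\sigma(\G')$ for simple sheaves $\G'$. It respects $\equiv$. Let a bar denote the involution $v\mapsto v^{-1}$ that fixes simple sheaves. The class $[\cC_\gamma]$ is bar invariant, by relative hard Lefschetz for a $\Gamma$-invariant ample class. The polynomial $b_\sigma[\cC_\gamma]=\sum(-v)^i\dim h_\sigma^i(\K)^\Gamma$ is bar invariant by Lemma \ref{l:h}. Therefore $b_\sigma$ commutes with the bar on the right side of \eqref{e:gen}. It follows that $\bar c\,b_\sigma[\G]=\bar c\,\overline{b_\sigma[\G]}$, which is (iii).
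\end{proof}

The same expansion gives the analytic input that we need. Formula \eqref{e:rs} below is the classical Rankin--Selberg identity, cf. \cite{Ly}.

\begin{prop}\label{p:bessel}
Let $\G$ be a simple sheaf defined over $k_{m_0}$, and let $m_0\mid m$. Then, one has:

\vi $\int_{\Pi_m}|\widehat\G(\sigma)|^2d\sigma\leq1+O(Q^{-1/2})$.

\vii If $\G\not\cong\W$ over $\bar k$, then $\int_{\Pi_m}\widehat\G(\sigma)\,d\sigma=O(Q^{-1/4})$.
\end{prop}

\begin{proof}
Let $f_\sigma^N$ be the restriction of $f_\sigma$ to $\B^N$. By \eqref{e:cs} and \eqref{e:P0},
\[\langle P_D,f_\sigma\rangle=\pm\mathrm{vol}_D^{1/2}\prod_x\tr\bigl(\sigma(\Fr_x),V_{\lambda_x}\bigr),\]
with a sign independent of $\sigma$. For $N>2n^2(g-1)$, apply Lemma \ref{l:fourier} to $\overline{f^N_{\sigma'}}$ and pair the result with $f_\sigma$. Cuspidality and the Cauchy identity give
\begin{equation}\label{e:rs}
\frac{Q^e-1}{Q-1}\,\bigl\langle f^N_\sigma,\overline{f^N_{\sigma'}}\bigr\rangle=\text{the coefficient of }t^N\text{ in }L(\sigma\otimes\sigma'^\vee,t).
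\end{equation}
If $\sigma\not\cong\sigma'$ over $\bar k$, this $L$-function is a polynomial of degree $2n^2(g-1)<N$. If $\sigma=\sigma'$, it has denominator $(1-t)(1-Qt)$, and its numerator has $2d$ inverse roots of absolute value $Q^{1/2}$. Hence the functions $f_\sigma^N$ coming from different circles are orthogonal, and
\[\|f_\sigma^N\|^2=Q^d\bigl(1+O(Q^{-1/2})\bigr).\]
Tensoring with a line bundle, we get the same statements for every $N$.

By \cite{La}, the circles in $\Pi_m$ correspond to the irreducible local systems on $\X_{\bar k}$ fixed by $\Fr^m$. By the main theorem of Yu \cite{Yu}, their number is $Q^d(1+O(Q^{-1/2}))$.

From now on, restrict all functions to $\U$. For simple sheaves that are nonzero on $\U$, one has $\|t_\G\|^2=1+O(Q^{-1/2})$, and $\langle t_\G,\overline{t_{\G'}}\rangle=O(Q^{-1/2})$ if $\G\not\cong\G'$ over $\bar k$. This is Katz's orthogonality theorem \cite[\S1.7]{Ka1}, applied to a presentation of $\U^N$ as the quotient of a variety by a projective linear group. Part (i) is now Bessel's inequality.

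Twisting $\sigma$ by $z\in U(1)$ multiplies $f_\sigma^N$ by $z^N$. So in (ii) we may assume that $\G$ is supported on $\B^0$. Put $w=\int f_\sigma^0\,d\sigma$. The estimates above give $\|w\|^2=1+O(Q^{-1/2})$, and $\langle t_\W,w\rangle=1$ by our normalization. Therefore $\|w-\overline{t_\W}\|=O(Q^{-1/4})$. We conclude that
\[\int\widehat\G\,d\sigma=\langle t_\G,w\rangle=\langle t_\G,\overline{t_\W}\rangle+O(Q^{-1/4})=O(Q^{-1/4}).\qedhere\]
\end{proof}

\section{Convolution and generic vanishing}

Let $\T$ be the following category. Its objects are the complexes on $\B_{\bar k}$ that are locally finite sums of shifts of simple sheaves. Its morphisms are those of the derived category, modulo the ones killed by $H_\sigma$ for all $m$ and all $\sigma\in\Pi_m$.

A complex that vanishes on $\U$ is zero in $\T$. So every object is a finite sum of shifts of simple sheaves with endomorphism ring $\C$. Thus $\T$ is a Krull--Schmidt category, and idempotents split in it. Pull-back by Frobenius induces an autoequivalence $\Phi$ of $\T$.

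\begin{thm}\label{t:conv}
The category $\T$ has a rigid symmetric monoidal structure $*$, with unit $\W$, such that each $H_\sigma$ is a tensor functor to graded vector spaces with the Koszul sign rule. The functor $\Phi$ is a tensor functor. For $\sigma\in\Pi_m$, Frobenius gives an isomorphism of tensor functors $H_\sigma\circ\Phi^m\cong H_\sigma$.
\end{thm}

\begin{proof}
By Corollary \ref{c:pure}(i) and Lemma \ref{l:eis}(i), $\T$ is obtained from the objects $T_\K\W$, for pure kernels $\K$, by adjoining finite sums and summands. So it suffices to construct the structure on these objects. We have $H_\sigma(T_\K\W)=h_\sigma(\K)$. By the definition of $\T$, a morphism $a:T_\K\W\to T_{\K'}\W$ is determined by the family of linear maps $a_\sigma:h_\sigma(\K)\to h_\sigma(\K')$. Call a family \emph{admissible} if it arises in this way. We put
\[T_\K\W*T_{\K'}\W=T_{\K\boxtimes\K'}\W.\]

By \eqref{e:mult}, the morphism $T_{\K''}(a)$ induces the family $\mathrm{id}\otimes a_\sigma$. The compatibility of Hecke functors with permutations shows that the associativity and commutativity constraints of graded vector spaces form admissible families. Hence the tensor product of two admissible families is admissible. All coherence identities hold, since they can be checked after applying the $H_\sigma$.

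For $\K=(I,\cP,V)$, put $\K^\vee=(I,\mathbb D\cP,V^*)$. Let $\Delta$ be the diagonal of $\X^I\times\X^I$, and let $\omega$ be the dualizing complex of $\X^I$. Restriction to $\Delta$, the pairings $V^*\otimes V\to\C$ and $\mathbb D\cP\otimes\cP\to\omega$, and the trace map give
\[T_{\K^\vee\boxtimes\K}\W\to H^\bullet(\X^I,\omega)\otimes\W\to\W.\]
Dually, the maps $\C\to V\otimes V^*$ and $\Delta_*\Ql\to\cP\boxtimes\mathbb D\cP$ give
\[\W\to H^\bullet(\X^I,\Ql)\otimes\W\to T_{\K\boxtimes\K^\vee}\W.\]
Under $H_\sigma$, these become the evaluation and coevaluation of Poincar\'e duality for $\cP\otimes V_\sigma$. So they satisfy the duality identities in $\T$. The assertions about $\Phi$ hold because the Hecke functors and $\W$ are defined over $k$, and \eqref{e:mult} respects Frobenius.
\end{proof}

For any object $X$, the Euler characteristic of $H_\sigma(X)$ is the categorical dimension of $X$, an element of $\End(\W)=\C$. It is therefore independent of $\sigma$. Together with Corollary \ref{c:pure}, this proves Theorem \ref{main}(i).

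Cohomology in positive degrees has large Frobenius eigenvalues, but their contributions to $\widehat\F(\sigma)$ might cancel. We use the product to pass to a sheaf for which cancellation is impossible.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\sigma\in\Pi_m$ be such that $H=H_\sigma(\F)$ is not concentrated in degree $0$. By part (i), its top degree $i$ is positive. The number $a=\dim H^i$ is bounded independently of $\sigma$.

Let $X\subset\F^{*a}$ be the image of the antisymmetrizer if $i$ is even, and of the symmetrizer if $i$ is odd. In both cases, the top component of $H_\sigma(X)$ is the line $\det H^i$, in degree $ai$. Decompose $X$ into shifts of simple sheaves. Exactly one summand, a shift of some $\G$, contributes to this degree. Since $\Phi X\cong X$ and $H_\sigma\Phi^m\cong H_\sigma$, uniqueness gives $\Phi^m\G\cong\G$. The top component of $H_\sigma(\G)$ is a line. Let $b$ be its degree.

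We claim that $b\geq1$. Otherwise, $H_\sigma(\G)$ is one dimensional by Corollary \ref{c:pure}(iii). Let $\varepsilon\in\End(\F^{*a})$ be the projection to $X$, followed by the projection to our summand. Then $H_\sigma(\varepsilon)$ is the ordinary antisymmetrizer on $(H^i)^{\otimes a}$, and it is zero in all other degrees. By rigidity, we can take the partial trace of $\varepsilon$ over $a-1$ factors. This is an endomorphism $\pi$ of $\F$ in $\T$, and $H_\sigma(\pi)$ is $\pm1/a$ times the projection of $H$ onto $H^i$.

On the other hand, $\F$ is a semisimple perverse sheaf over $\bar k$, so $\pi$ acts through the multiplicity spaces. The image of $H_\sigma(\pi)$ is thus a direct sum of spaces $H_\sigma(\G')$, for simple sheaves $\G'$. By Corollary \ref{c:pure}(iii), a nonzero sum of this kind cannot be concentrated in degree $i>0$. The claim follows.

As $m$ and $\sigma$ vary, $\G$ stays in a finite set, since $a$ is bounded. Give each member of this set a Weil structure of weight $0$ over its minimal field of definition. By Corollary \ref{c:pure}(ii), for large $Q$ we have
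\[|\widehat\G(\sigma)|\geq Q^{b/2}-O(Q^{(b-1)/2})\geq\tfrac12Q^{1/2}.\]
By Proposition \ref{p:bessel}(i), for each $\G$ this happens on a set of measure $O(Q^{-1})$.
\end{proof}

\section{The Sato--Tate group}

We say that $\sigma$ is \emph{good} for a perverse sheaf if $H_\sigma$ of that sheaf is concentrated in degree $0$. Given finitely many simple sheaves, apply Theorem \ref{main}(ii) to the sum of their Frobenius conjugates. We see that, outside a set of measure $O(Q^{-1})$, every $\sigma\in\Pi_m$ is good for all of them. In particular, $r(\G)\geq0$ for every simple sheaf $\G$.

Call an object of $\T$ \emph{negligible} if it is a sum of shifts of simple sheaves with $r=0$. Let $\overline\T$ be the quotient of $\T$ by the morphisms that factor through negligible objects. Let $\mathrm{Perv}\subset\overline\T$ be the full subcategory of objects isomorphic to perverse sheaves. This quotient construction follows \cite{AK,KW}.

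\begin{prop}\label{p:tann}
The product $*$ makes $\mathrm{Perv}$ a semisimple Tannakian category. Its simple objects are the simple sheaves $\G$ with $r(\G)>0$, and $r$ is its dimension function.
\end{prop}

\begin{proof}
If $X$ is negligible, then $H_\sigma(X)=0$ for some $\sigma$. Then $H_\sigma$ kills every summand of $X*Y$, so $X*Y$ is negligible. Thus $\overline\T$ is rigid symmetric monoidal. By Krull--Schmidt, the identity of a simple sheaf with $r>0$ does not factor through a negligible object. Hence $\mathrm{Perv}$ is semisimple abelian, with the stated simple objects.

Let $\F,\F'$ be perverse, and let $\G[j]$ be a summand of $\F*\F'$, or of $\F^\vee$, with $r(\G)>0$. Applying $H_\sigma$ for some $\sigma$ that is good for $\F$, $\F'$ and $\G$, we get $j=0$. So $\mathrm{Perv}$ is stable under products and duals. All its dimensions are nonnegative integers, so it is Tannakian by \cite[Th\'eor\`eme 7.1]{De2}.
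\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
We may assume that $r>0$. The tensor subcategory of $\mathrm{Perv}$ generated by $\F$ has a fiber functor $o$ over $\C$, unique up to isomorphism \cite[\S6]{De2}. So it is the category of representations of a reductive subgroup $\sG\subset GL(o(\F))=GL_r$. If $\F$ is geometrically simple, then $\C^r$ is an irreducible representation.

Let $R$ be a representation of $GL_r$ of the form $S_\lambda(\C^r)\otimes S_\mu(\C^r)^*$, where $S_\lambda,S_\mu$ are Schur functors. The characters of such representations span a dense space of class functions on $U(r)$. The object $X=S_\lambda(\F)*S_\mu(\F)^\vee$ of $\T$ inherits an isomorphism $\Phi X\cong X$. For each non-negligible simple summand $\G$ of $X$, put $M_\G=\Hom_{\overline\T}(\G,X)$. Fix a Weil structure of weight $0$ on $\G$ over its minimal field of definition, taking the given one for $\W$.

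Suppose that $\sigma\in\Pi_m$ is good for $\F$ and for all simple sheaves that occur in $X$. Then $H_\sigma$ kills the negligible summands, and
\[R\bigl(H^0_\sigma(\F)\bigr)=\bigoplus_\G M_\G\otimes H^0_\sigma(\G),\]
compatibly with Frobenius. By purity, Frobenius has eigenvalues of absolute value $1$ on each $M_\G$. Taking traces, we get
\[\tr R(\theta_\sigma)=\sum_{\Phi^m\G\cong\G}\tr(\Fr^m,M_\G)\,\widehat\G(\sigma).\]
The excluded set has measure $O(Q^{-1})$. By Proposition \ref{p:bessel}(i) and Cauchy--Schwarz, the integral of $|\widehat\G|$ over it is $O(Q^{-1/2})$. Since $\widehat\W=1$, Proposition \ref{p:bessel}(ii) yields
\begin{equation}\label{e:weyl}
\int_{\Pi^\circ_m}\tr R(\theta_\sigma)\,d\sigma=\tr(\Fr^m,M_\W)+O(Q^{-1/4}),\qquad M_\W=R^{\sG}.
\end{equation}

It remains to write the main term as an integral. Choose a tensor isomorphism $o\cong o\circ\Phi$. Composing it with $\Phi\F\cong\F$, we get an element $\xi\in GL_r$. For every $R$, the operator $R(\xi)$ preserves $R^\sG$ and acts there as Frobenius. A reductive group is the pointwise stabilizer of its tensor invariants, so $\xi$ normalizes $\sG$. Replace $\xi$ by its semisimple part. This does not change the traces in \eqref{e:weyl}.

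The Zariski closure $\sG'$ of $\sG\cdot\xi^\Z$ is reductive, and $\sG'/\sG$ is diagonalizable. Each character of $\sG'/\sG$ occurs in some $R^\sG$, so it has absolute value $1$ at $\xi$. Hence, after multiplying $\xi$ by an element of $\sG$, we may assume that it lies in a maximal compact subgroup $\sC'\subset\sG'$. Conjugate $\sC'$ into $U(r)$. The group $\sC=\sC'\cap\sG$ is maximal compact in $\sG$, so
\[\tr(\Fr^m,M_\W)=\tr(\xi^m,R^\sC)=\int_\sC\tr R(\xi^mc)\,dc.\qedhere\]
\end{proof}

\begin{rem}\label{r:joint}
If $\F=\bigoplus\F_j$, then $\sG$ and $\xi$ preserve the summands. Using products of Schur functors of the $\F_j$, the same proof gives the joint distribution of the Frobenius classes in $\prod U(r(\F_j))$.
\end{rem}

\section{The degree over the Hitchin base}

In this section, we work over $\bar k$ and assume that $p>2n^2g$. We recall the properties of the singular support $\SSu$ and the characteristic cycle $\CC$ that we need. Part (i) below is due to Beilinson \cite{Be} and Saito \cite{Sa}, part (ii) is the main theorem of Abe \cite{Ab}, and part (iii) is \cite[Proposition 3.4]{SY}. They pass to $\Ql$-coefficients by reduction modulo $\ell$, see \cite{UYZ,Ba}.

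\begin{thm}\label{t:cc}
Let $X$ be a smooth variety and $\cC$ a complex on $X$.

\vi The cycle $\CC$ is additive and commutes with smooth pull-back, shifted by the relative dimension. For a perverse sheaf, it is effective with support $\SSu$. If $X$ is projective, the intersection number of $\CC(\cC)$ with the zero section is $\chi(X,\cC)$.

\vii Let $f:X\to Y$ be a proper map to a smooth variety, with correspondence $T^*X\xleftarrow{a}X\times_YT^*Y\xrightarrow{b}T^*Y$. Then $\SSu(f_*\cC)$ lies in $\Lambda=b(a^{-1}\SSu(\cC))$, and $\CC(f_*\cC)=b_*a^!\CC(\cC)$ in $CH_{\dim Y}(\Lambda)[1/p]$.

\viii The cycle $\CC(\cC)$ is determined by the numbers $\chi_c(X',\cC)$, for all varieties $X'\to X$.
\end{thm}

Let $\eta$ be the generic point of $A$. The spectral curve over $\eta$ is smooth and geometrically connected, since this is true of the curve $y^n=a$, for $a\in H^0(K^n)$ with simple zeros. The fiber $J=h^{-1}(\eta)$ is its Picard scheme, and the components of $J$ are projective. A Higgs field in $J$ has no invariant subsheaf of rank $0<j<n$, and it is a regular matrix at every point of $\X$. By \eqref{e:vu}, its underlying bundle is not very unstable.

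Let $Z$ be a smooth projective variety and $\cC$ a complex on $Z\times\B$. The restriction of $\CC(\cC)$ to $T^*Z\times J$ is a cycle of dimension $\dim Z$. Its class is the pull-back of a unique class $z(\cC)\in CH_0(Z\times J)$. We put $\deg_h\cC=\deg z(\cC)$. When $Z$ is a point, this is the earlier definition.

Theorem \ref{t:cc}(ii) may be used to compute these degrees, although $\B$ is a stack. Indeed, $\U^N$ is a quotient stack. So there is a vector bundle over it with an open subscheme whose complement has arbitrarily large codimension in the fibers \cite{EG}. Base change to this scheme does not affect the relevant Chow groups of $T^*Z\times J$.

For $x:Z\to\X$ and a representation $V$ of $GL_n$, let $T_{V,x}$ be the Hecke functor at $x$, acting on complexes on $Z\times\B$.

\begin{lem}\label{l:deg}
\vi Direct image along $Z\times\B\to\B$ preserves $\deg_h$.

\vii One has $\deg_h(T_{V,x}\cC)=\dim V\cdot\deg_h\cC$.

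\viii One has $\deg_h(\cP\boxtimes\W)=\chi(Z,\cP)$.

\viv If $\G$ is Eisenstein, then $\deg_h\G=0$.
\end{lem}

\begin{proof}
Part (i) follows from Theorem \ref{t:cc}(ii), where $a^!$ is the intersection with the zero section of $T^*Z$.

The representation ring is generated by the exterior powers and the inverse of the determinant. So in (ii) we may take $V=\wedge^j\C^n$. Let $\mathcal Y$ classify triples $(z,E'\subset E)$, where $E/E'$ is a $j$-dimensional subspace of the fiber of $E'(x(z))$ at $x(z)$. The maps $\sfq,\sfp:\mathcal Y\to Z\times\B$ that remember $E'$, resp. $E$, are Grassmannian bundles. We have $T_{V,x}=\sfp_*\sfq^*[j(n-j)]$.

A covector $\sfq^*(\zeta,\phi')$ vanishes along the fibers of $\sfp$ if and only if $\phi'$ preserves the subspace $E/E'$. In that case, $\phi'$ extends to a Higgs field on $E$ with the same characteristic polynomial. Over $Z\times J$, the scheme $R$ of invariant subspaces is the zero locus of a vector field along the Grassmannian fibers, twisted by $x^*K$. It is finite, since $\phi'$ is regular. So it is flat of degree $\binom nj$, and it is cut out by a regular section.

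Thus, over $\eta$, the cotangent correspondence is the pull-back of $T^*Z$ to $R$. Its two identifications with this vector bundle differ by a translation, which acts trivially on Chow groups. Theorem \ref{t:cc} now shows that $z(T_{V,x}\cC)$ is obtained from $z(\cC)$ by flat pull-back to $R$ and proper push-forward, after inverting $p$. This proves (ii).

For (iii), Lemma \ref{l:unit}(ii) allows us to replace $\CC(\cP\boxtimes\W)$ by the product of $\CC(\cP)$ with the conormal stack $H^0(\End E_0\otimes K)/\Aut E_0$. A Higgs field on $E_0$ is upper triangular, except for $n-1$ constant entries just below the diagonal. These entries are nonzero over $\eta$. On the locus where they are nonzero, reduction to a companion matrix identifies the conormal stack with $A$. So it has degree one, and (iii) follows from the index formula.

For (iv), note that $\sfp^*\phi$, on the stack of pairs $E'\subset E$ of \S3, vanishes along the fibers of $\sfq$ only if $\phi$ preserves $E'$. Hence the singular support of $\cP\boxtimes\Eis(\G')$ does not meet $T^*Z\times J$. By the description in (ii), the Hecke functors preserve this property. So do direct image along $Z$ and passage to summands. Therefore $\SSu(\G)$ does not meet $J$.
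\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Extend $r$ to all complexes as the Euler characteristic of $H_\sigma$. Both $r$ and $\deg_h$ are additive, depend only on the restriction to $\U$, and vanish on Eisenstein sheaves. By Lemma \ref{l:deg} and \eqref{e:chi}, for any kernel,
\begin{equation}\label{e:degK}
\deg_h(T_\K\W)=\dim V\cdot\chi(\X^I,\cP)=r(T_\K\W).
\end{equation}

Both invariants are unchanged by tensoring bundles with $\mathcal O(\pm x)$. So we may assume that $\F$ is supported on $\B^N$, where $2n^2(g-1)<N\leq2n^2(g-1)+n$. Then $N<p$, so each group $\Gamma$ in Proposition \ref{p:gen} has order prime to $p$. It acts freely on $\X^I_\circ$, and $\cP$ is extended by zero from there. By Deligne's theorem on covers of degree prime to $p$,
\[r(T_\K\W)=|\Gamma|\,r(T^\Gamma_\K\W),\qquad\chi_c(X',T_\K\W)=|\Gamma|\,\chi_c(X',T^\Gamma_\K\W)\]
for every variety $X'\to\B$. By Theorem \ref{t:cc}(iii), $\CC(T_\K\W)=|\Gamma|\CC(T^\Gamma_\K\W)$. So \eqref{e:degK} shows that $r$ and $\deg_h$ agree on $T^\Gamma_\K\W$. Setting $v=1$ in Proposition \ref{p:gen}, we get $e\cdot r(\F)=e\cdot\deg_h\F$.
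\end{proof}

To deduce Corollary \ref{c:sub}, let $\cC$ be the extension by zero of $\Ql[s](s/2)$ from $S$. It has weights $\leq0$ and perverse degrees $\leq0$. So only ${}^p\!H^0(\cC)$ can have constituents of weight $0$, and these form a geometrically semisimple quotient. No nonzero quotient is supported on a proper closed subset of $\overline S$, because the restriction of $\cC$ to such a subset has perverse degrees $<0$. Thus $\IC(S)$ is the only constituent of weight $0$. Only finitely many others meet $\U$, and they have weights $\leq-1$. Applying Theorem \ref{main}(ii) to each of them gives the asymptotic formula, in any characteristic. Finally, $\CC(\IC(S))$ is effective and contains the conormal bundle of the smooth locus of $S$. The bound on $r$ now follows from Theorem \ref{main}(iv).

\section{Additional comments and questions}

\subsection{Periods of Hamiltonian spaces}
Let $Y$ be an affine $GL_n\times\Gm$-variety over $k$, and let $L$ be a line bundle on $\X$. The stack of sections of $Y_L/GL_n$ is affine and of finite type over $\Bun_n$. For smooth $Y$, its conormal is a Lagrangian of Gaiotto's type, with $M=T^*Y$. The corresponding period in degree $N$ is
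\[\sum_{E\in\B^N(k_m)}\frac{f_\sigma(E)\cdot\#\{\text{sections of }Y_{E,L}\}}{|\Aut E|}.\]
The number of sections is a trace function. By Theorem \ref{main}, outside a set of measure $O(Q^{-1})$ this period equals a finite sum $\sum_j\pm Q^{w_j/2}\tr\theta_\sigma(\F_j)$. The pure perverse sheaves $\F_j$, the signs and the integers $w_j$ are independent of $m$ and $\sigma$. Remark \ref{r:joint} gives the joint law of the terms. No sphericity or multiplicity one hypothesis is involved.

For a simple sheaf $\G$ over $k$, the theorem gives a dichotomy. If $r(\G)=0$, then $\widehat\G(\sigma)=0$ outside a set of measure $O(Q^{-1})$. If $r(\G)>0$, then $\int_\sC|\tr\xi^mc|^2dc=1$ by Schur's lemma, so $\widehat\G(\sigma)\neq0$ on a set of measure at least $r(\G)^{-2}-o(1)$. For $p>2n^2g$, the second case occurs if and only if $\SSu(\G)$ dominates the Hitchin base.

\subsection{Values of cusp forms}
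Let $E$ be a stable bundle over $k$ with no nonzero nilpotent Higgs field over $\bar k$. The Hitchin map on $T^*_E\B$ is then finite, of degree $\prod_{i=2}^ni^{(2i-1)(g-1)}$. Apply Corollary \ref{c:sub} to $S=\{E\}$. For $p>2n^2g$, we find that the values $f_\sigma(E)$ are asymptotically distributed as traces on the cosets $\xi^m\sC$, in an irreducible representation of at least this dimension. Our arguments do not determine the group $\sC$.

\begin{quest}
For general $\X$ and $E$, does $\sC$ contain one of the classical groups $SU(r)$, $SO(r)$, $USp(r)$?
\end{quest}

A positive answer would imply that these distributions become Gaussian as $g\to\infty$. This would be a function field form of the random wave conjecture.

\subsection{Other groups}
We expect Theorem \ref{main} to hold for other reductive groups. The proof of Proposition \ref{p:gen} uses the mirabolic subgroup, so a different argument would be needed there.

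{\small
\begin{thebibliography}{FGKVV}

\bibitem[Ab]{Ab} T. Abe, {\em Ramification theory from homotopical point of view, I, II.} Part I: arXiv:2206.02401.

\bibitem[AK]{AK} Y. Andr\'e, B. Kahn, {\em Nilpotence, radicaux et structures mono\"{\i}dales.} Rend. Sem. Mat. Univ. Padova 108 (2002).

\bibitem[BS]{BS} A. Bah, K. V. Shuddhodan, {\em Uniform stratified vanishing and equidistribution on $\mathbb G_m^d$.} arXiv:2608.00304.

\bibitem[Ba]{Ba} O. Barrett, {\em The singular support of an $\ell$-adic sheaf.} Tunis. J. Math. 6 (2024).

\bibitem[Be]{Be} A. Beilinson, {\em Constructible sheaves are holonomic.} Selecta Math. 22 (2016).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\em Faisceaux pervers.} Ast\'erisque 100 (1982).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, {\em Relative Langlands duality.} arXiv:2409.04677.

\bibitem[CW]{CW} K. Chen, Z. Wang, {\em Gross--Prasad conjecture in geometric Langlands.} arXiv:2610.36377.

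\bibitem[De1]{De1} P. Deligne, {\em La conjecture de Weil, II.} Publ. Math. IH\'ES 52 (1980).

\bibitem[De2]{De2} \bysame, {\em Cat\'egories tannakiennes.} The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990.

\bibitem[EG]{EG} D. Edidin, W. Graham, {\em Equivariant intersection theory.} Invent. Math. 131 (1998).

\bibitem[FFK]{FFK} A. Forey, J. Fres\'an, E. Kowalski, {\em Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution.} arXiv:2109.11961.

\bibitem[FK]{FK} J. Franecki, M. Kapranov, {\em The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties.} Duke Math. J. 104 (2000).

\bibitem[FGKV]{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen, {\em Geometric realization of Whittaker functions and the Langlands conjecture.} J. Amer. Math. Soc. 11 (1998).

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, {\em On the geometric Langlands conjecture.} J. Amer. Math. Soc. 15 (2002).

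\bibitem[Ga]{Ga} D. Gaiotto, {\em S-duality of boundary conditions and the Geometric Langlands program.} arXiv:1609.09030.

\bibitem[G1]{G1} D. Gaitsgory, {\em On a vanishing conjecture appearing in the geometric Langlands correspondence.} Ann. of Math. 160 (2004).

\bibitem[G2]{G2} \bysame, {\em On de Jong's conjecture.} Israel J. Math. 157 (2007).

\bibitem[GR]{GR} V. Ginzburg, N. Rozenblyum, {\em Gaiotto's Lagrangian subvarieties via derived symplectic geometry.} Algebr. Represent. Theory 21 (2018).

\bibitem[HH]{HH} T. Hausel, N. Hitchin, {\em Very stable Higgs bundles, equivariant multiplicity and mirror symmetry.} Invent. Math. 228 (2022).

\bibitem[Hi]{Hi} N. Hitchin, {\em Spinors, Lagrangians and rank 2 Higgs bundles.} arXiv:1605.06385.

\bibitem[Il]{Il} L. Illusie, {\em Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P. Deligne).} Ast\'erisque 82--83 (1981).

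\bibitem[Ka1]{Ka1} N. Katz, {\em Moments, monodromy, and perversity.} Ann. of Math. Studies 159, 2005.

\bibitem[Ka2]{Ka2} \bysame, {\em Convolution and equidistribution.} Ann. of Math. Studies 180, 2012.

\bibitem[Ko]{Ko} M. Kontsevich, {\em Notes on motives in finite characteristic.} arXiv:math/0702206.

\bibitem[KW]{KW} T. Kr\"amer, R. Weissauer, {\em Vanishing theorems for constructible sheaves on abelian varieties.} J. Algebraic Geom. 24 (2015).

\bibitem[La]{La} L. Lafforgue, {\em Chtoucas de Drinfeld et correspondance de Langlands.} Invent. Math. 147 (2002).

\bibitem[Ly]{Ly} S. Lysenko, {\em Global geometrised Rankin--Selberg method for $GL(n)$.} arXiv:math/0108208.

\bibitem[Sa]{Sa} T. Saito, {\em The characteristic cycle and the singular support of a constructible sheaf.} Invent. Math. 207 (2017).

\bibitem[SY]{SY} T. Saito, Y. Yatagawa, {\em Wild ramification determines the characteristic cycle.} Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017). arXiv:1604.01513.

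\bibitem[Su1]{Su1} S. Sun, {\em $L$-series of Artin stacks over finite fields.} Algebra Number Theory 6 (2012).

\bibitem[Su2]{Su2} \bysame, {\em Decomposition theorem for perverse sheaves on Artin stacks over finite fields.} Duke Math. J. 161 (2012).

\bibitem[UYZ]{UYZ} N. Umezaki, E. Yang, Y. Zhao, {\em Characteristic class and the $\varepsilon$-factor of an \'etale sheaf.} Trans. Amer. Math. Soc. 373 (2020).

\bibitem[Yu]{Yu} H. Yu, {\em Comptage des syst\`emes locaux $\ell$-adiques sur une courbe.} Ann. of Math. 197 (2023). arXiv:1807.04659.

\bibitem[Zu]{Zu} B. Zurbuchen, {\em Equidistribution and convolution: arithmetic fiber functors.} arXiv:2602.21878.

\end{thebibliography}
}
\end{document}
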